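\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}
\title{The topological monodromy conjecture implies its strong form.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the two conjectures of Denef and Loeser \cite{DL} on the
location of the poles of the topological zeta function are equivalent. If the
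poles of all complex polynomials give monodromy eigenvalues, then the poles of
all complex polynomials are roots of the Bernstein--Sato polynomial. More
precisely, from any pole which is not a root we construct a polynomial, in
more variables, with a pole that gives no eigenvalue at any point.
\end{abstract}

\section{Introduction.}

Let $f\in\C[x_1,\dots,x_n]$ be a non-constant polynomial vanishing at a point
$o$. We begin with Bernstein's functional equation
$$
b(s)f^s=P(s)f^{s+1}.
$$
Here $P(s)$ is a differential operator, regular at $o$ and polynomial in $s$.
The monic $b$ of least degree for which such an equation holds is the
\emph{Bernstein--Sato polynomial} $b_{f,o}$. Its roots are negative rational
numbers \cite{Ka1}, and $-1$ is one of them. By Malgrange \cite{Ma} and
Kashiwara \cite{Ka2}, the map $s\mapsto\exp(2\pi is)$ sends the roots onto the
eigenvalues of the Milnor monodromy of $f$ at the points near $o$.

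Now take a log resolution $\pi$ of $f$, with
$\operatorname{div}(\pi^*f)=\sum N_iE_i$ and
$\operatorname{div}(\pi^*dx)=\sum(\nu_i-1)E_i$. Let $E_I^\circ$ be the set of
points lying on exactly the $E_i$ with $i\in I$. The \emph{topological zeta
function} of Denef and Loeser is
$$
Z_o(f;s)=\sum_I\chi\bigl(E_I^\circ\cap\pi^{-1}(o)\bigr)
\prod_{i\in I}\frac1{\nu_i+N_is}.
$$
Following Igusa's predictions for $p$-adic integrals, they made two
conjectures about its poles.

\begin{conj}\label{conj} (\cite[\S3.3]{DL}) For every $n$, $f$ and $o$ as
above, and every pole $s_0$ of $Z_o(f;s)$, the following hold.
\begin{description}
\item[(1)] (Monodromy Conjecture) $\exp(2\pi is_0)$ is an eigenvalue of the
Milnor monodromy of $f$ at some point of $f^{-1}(0)$.
\item[(2)] (Strong Monodromy Conjecture) $b_{f,o}(s_0)=0$.
\end{description}
\end{conj}

Statement {\bf(2)} implies {\bf(1)}. It appears to say much more, since
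{\bf(1)} concerns the topology of $f$ and sees $s_0$ only modulo $\Z$, while
the roots of $b_{f,o}$ move in topologically trivial families. For hyperplane
arrangements, for instance, {\bf(1)} was proved by Budur, Musta\c t\u a and
Teitler \cite{BMT}, and {\bf(2)} some fifteen years later by Davis and Yang
\cite{DY}. Statement {\bf(2)} is also known for plane curves (Loeser
\cite{Lo}), for a class of homogeneous polynomials in three variables (Bath
and Veys \cite{BV}), and for poles of order $n$ and $n-1$ (Nicaise and Xu
\cite{NX}, Esterov \cite{Es}). Budur, Shi and Zuo \cite{BSZ} obtain roots from
the log canonical modification. See \cite{Ve} for a survey.

Here we determine the relation between the two statements.

\begin{theo}\label{equiv} Parts {\bf(1)} and {\bf(2)} of Conjecture
\ref{conj} are equivalent.
\end{theo}

This is a consequence of the next result, in which nothing is assumed about
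the singularities of $f$ or the order of the pole.

\begin{theo}\label{main} Suppose that $s_0$ is a pole of $Z_o(f;s)$ with
$b_{f,o}(s_0)\ne0$. Then there are a polynomial $F$, a point
$o'\in F^{-1}(0)$ and a pole $s_1$ of $Z_{o'}(F;s)$ such that
$\exp(2\pi is_1)$ is not a monodromy eigenvalue of $F$ at any point of
$F^{-1}(0)$. The number $s_1$ is also a pole of the global topological zeta
function of $F$.
\end{theo}

In particular the local and global versions of both conjectures are all
equivalent. We do not prove either conjecture. Since $F$ has more variables
than $f$, the equivalence is between the statements for all polynomials, and
not within a fixed dimension or class. We do not treat the $p$-adic and
motivic versions of {\bf(2)}, nor the refinement that compares orders of poles
with multiplicities of roots.

The idea of the proof is to multiply the ambient space by a torus $T$. As
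$\chi(T)=0$, this removes eigenvalues. It would remove the pole as well, but
the pole survives if the volume form of $T$ has a multiple pole along a
hyperplane $\Gamma$. Such a form is allowed in the conjecture only if it can
be made to come from an affine space. To achieve this we pinch the variety
into a family of cusps along $\Gamma$, which does not change its topology, and
we try to make the result a complete intersection. The obstruction is the
residue along $\Gamma$. In Section \ref{sres} we remove it by means of the
functional equation, using one coordinate of $T$ for each root of $b_{f,o}$.
Because $s_0$ is not a root, these coordinates acquire non-integral exponents
at $s_0$, and no eigenvalue reappears at the boundary of $T$
(Section \ref{scusp}). In Section \ref{spol} we smooth the cusps and pass to a
single polynomial. The computation needed for these last two steps is done in
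Section \ref{syom}.

Poles without eigenvalues are known on singular surfaces and for non-standard
volume forms, see Rodrigues \cite{Ro} and N\'emethi and Veys \cite{NV}. The
link between poles and exactness of multivalued forms goes back to \cite{Lo}
and to Denef and Jacobs \cite{DJ}. The function $\sum\xi_iF_i$ of
Section \ref{spol} was used by Musta\c t\u a \cite{Mu} to reduce {\bf(2)} for
ideals to {\bf(2)} for hypersurfaces. The eigenvalue formulas of
Section \ref{syom} are variants of those for Yomdin series in \cite{Sa,GLM};
for zeta functions of related singularities see \cite{AGGL}.

\section{Preliminaries.}

\subsection{Notation and conventions.}

Varieties are complex, reduced and of pure dimension, but may be reducible. A
\emph{volume form} is a regular form of top degree without zeros. We write
$\int\,d\chi$ for integration of constructible functions with respect to the
Euler characteristic. We use resolution of singularities in the form that
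leaves the simple normal crossing locus untouched. Thus a projective log
resolution given over an open subset can be extended.

A \emph{degeneration} $(X,h)$ is a variety with a regular function such that
$X^*=\{h\ne0\}$ is dense. We put $X_0=\{h=0\}$. A prime divisor over $X$ is
\emph{vertical} if $h$ vanishes on it and \emph{horizontal} otherwise. The
\emph{Gelfand--Leray form} of a reduced complete intersection
$F_1=\dots=F_c=0$ in an open subset of affine space is
$dx/(dF_1\wedge\dots\wedge dF_c)$. It generates the dualizing sheaf.

\subsection{Nearby cycles.}

For a constructible complex $\mathcal K$ on $X^*$ and $\lambda\in\C^*$, let
$\chi_\lambda(\mathcal K,h)$ be the function on $X_0$ whose value at $x$ is
the Euler characteristic of the generalized $\lambda$-eigenspace of the
monodromy on $H^*(\psi_h\mathcal K)_x$. It is additive in $\mathcal K$ and
commutes with proper direct images. For the constant sheaf we write
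$\chi_\lambda(X,h)$. Suppose that $X^*$ is smooth and $\pi$ is a log
resolution of $h$ which is an isomorphism over $X^*$, with
$\operatorname{div}(h)=\sum h_iE_i$. A'Campo's formula \cite{AC} reads
\begin{equation}\label{acampo}
\chi_\lambda(X,h)(x)=\sum_{i:\ \lambda^{h_i}=1}
\chi\bigl(E_i^\circ\cap\pi^{-1}(x)\bigr).
\end{equation}

\begin{lemma}\label{denef} (\cite[Lemma 4.6]{De}) Let $F$ be a polynomial on
an affine space $X$. If $\chi_\lambda(X,F)$ is identically zero, then
$\lambda$ is not a monodromy eigenvalue of $F$ at any point.
\end{lemma}

Let $X^*$ be smooth and let $G$ be a second regular function, with $\{G\ne0\}$
dense. Denote by $\psi_{G,\mu}\C$ the generalized $\mu$-eigenspace of the
nearby cycles of $G$ on $X^*$, and put
$$
\kappa_{\mu,\eta}=\chi_\eta(\psi_{G,\mu}\C,h).
$$

\begin{lemma}\label{iter} Let $\pi$ be a log resolution of $Gh$ which is an
isomorphism over $\{Gh\neq0\}$, and let $G_i,h_i$ be the orders of $G,h$ along
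$E_i$. Then $\kappa_{\mu,\eta}(x)$ is the sum of
$\chi(E^\circ_{\{i,j\}}\cap\pi^{-1}(x))$ over the pairs with $E_i$ horizontal,
$E_j$ vertical, $\mu^{G_i}=1$ and $\mu^{G_j}\eta^{h_j}=1$.
\end{lemma}

\begin{proof} By properness it is enough to compute at a point of
$E_I^\circ$, where $I$ has both horizontal and vertical elements. There $G$
and $h$ are monomials in suitable coordinates. The stalk of $\psi_h\psi_G\C$
is the cohomology of a fibre of the corresponding homomorphism
$(S^1)^I\to(S^1)^2$, and the two monodromies act by translations. If $|I|>2$,
every joint eigenspace has Euler characteristic zero. If $I=\{i,j\}$, we get
the regular representation of $\Z^2/\langle(G_i,0),(G_j,h_j)\rangle$.
\end{proof}

\subsection{Zeta functions.}\label{szeta}

Let $(X,h)$ be a degeneration with $X^*$ smooth. Let $\Omega$ be a rational
form of top degree whose divisor on $X^*$ is either zero or $-m\Gamma$, with
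$\Gamma$ smooth and $m\ge2$. Take a log resolution $\pi$ of $X_0\cup\Gamma$
which is an isomorphism over $X^*$. For each component $E_i$, including those
of $\Gamma$, put $h_i=\ord_{E_i}h$ and $\nu_i=1+\ord_{E_i}\Omega$. Define
$$
Z_x(X,h,\Omega;z)=\sum_I\chi\bigl(E_I^\circ\cap\pi^{-1}(x)\bigr)
\prod_{i\in I}\frac1{\nu_i+h_iz},\qquad Z=\int_{X_0}Z_x\,d\chi .
$$
For a polynomial and $\Omega=dx$, the function $Z$ is the global topological
zeta function up to an additive constant.

The sum does not change on passing to a higher model. When the $\nu_i$ are
positive this is the invariance theorem of \cite[\S3]{DL}. The weights
$\nu_i+h_iz$ on the higher model are affine functions of those on the lower
one. So the invariance is an identity of rational functions in the weights,
and it holds whenever no denominator vanishes identically. Hence $Z_x$ is
independent of $\pi$ and can be computed \'etale locally. If $\Omega$ is a
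volume form on $X^*$, we may also blow up inside $X^*$, provided that we
include the new divisors among the $E_i$.

For a strictly convex rational cone $C$ and a linear form $\ell$, put
$J(C;\ell)=\int_Ce^{-\ell}$, with the measure normalized by the lattice in the
span of $C$. This is a rational function of $\ell$. It is additive under
subdivision, and it is regular unless $\ell$ vanishes on an extremal ray of
$C$. If $C$ is spanned by part of a lattice basis $\rho_1,\dots,\rho_j$, then
$J(C;\ell)=\prod1/\ell(\rho_i)$. Suppose that $X$ is the toric variety of a
full-dimensional cone $C$, that $h$ is a monomial, and that $\Omega$ is the
product of a unit, a monomial $\nu$ and the invariant form. Orbits of positive
dimension have Euler characteristic zero. So a toric resolution gives, at the
fixed point $x$,
\begin{equation}\label{toric}
Z_x(X,h,\Omega;z)=J(C;\nu+zh),
\end{equation}
where monomials are viewed as linear forms on $C$. An additional smooth factor
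changes nothing.

\begin{defin} A pole $z_0$ of $Z(X,h,\Omega;z)$ is \emph{stray} if
$\chi_\lambda(X,h)$ is identically zero for $\lambda=\exp(2\pi iz_0)$.
\end{defin}

Multiplying $\Omega$ by a power of $h$ shifts the poles by an integer and
takes stray poles to stray poles.

\section{Removing the residue.}\label{sres}

Until the end of Section \ref{spol} we fix $f$, $o$ and $s_0$ as in
Theorem \ref{main}, and write $b=b_{f,o}$. We first replace the germ at $o$ by
an open set whose coordinate ring is generated by units.

\begin{lemma}\label{open} There are polynomials $g_1,\dots,g_r$ generating the
algebra $\C[x]$ such that $U=\{g_1\cdots g_r\ne0\}$ has the following
properties: $b(s)f^s=Pf^{s+1}$ for some $P\in\cD(U)[s]$, and $s_0$ is a pole
of $Z(U,f,dx;s)$.
\end{lemma}

\begin{proof} The functional equation holds on $\{g_1\ne0\}$ for some $g_1$
with $g_1(o)\ne0$. Let $j$ be the order of the pole of $Z_o(f;s)$ at $s_0$.
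The coefficient of $(s-s_0)^{-j}$ in $Z_x(f;s)$ is a non-zero constructible
function of $x\in\{f=0,\ g_1\ne0\}$. After multiplying $g_1$ by another
polynomial, we may assume that it is a non-zero constant on a non-empty
irreducible closed subset $C$ of $\{g_1\neq0\}$, and zero elsewhere.

Remove $l$ general affine hyperplanes from $C$. What is left has Euler
characteristic $\sum_{i\le\dim C}(-1)^i\binom li\chi_i$, where $\chi_i$ is the
Euler characteristic of a general linear section of codimension $i$. This is a
non-zero polynomial in $l$, because $\chi_{\dim C}>0$. Choose $l\ge n$ at
which it does not vanish, and let $g_2,\dots,g_{l+1}$ be the equations of the
hyperplanes.
\end{proof}

For an integer $k\ge1$, let $T=(\C^*)^k$ with coordinates $w_1,\dots,w_k$, and
set
$$
Y=U\times T,\qquad y=(y_1,\dots,y_d)=(g_1,\dots,g_r,w_1,\dots,w_k),
$$
$$
L=1-w_1-\dots-w_k .
$$
The $y_i^{\pm1}$ generate $\cO(Y)$. For $\beta,\gamma\in\C^d$ we consider the
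multivalued functions
$$
H=f\prod y_i^{\gamma_i},\qquad
y^{-\beta\gamma}=\prod y_i^{-\beta_i\gamma_i}.
$$
Only their logarithmic derivatives, which are algebraic, enter the next
statement.

\begin{theo}\label{residue} There are $k\ge1$ and negative rational numbers
$\beta_1,\dots,\beta_d$, all different from $s_0$, with the following
property. For every integer $m>k$ there are a non-empty Zariski open set
$\mathcal G\subset\C^d$, a finite set $S\subset\Z^d$ and an integer $e\ge0$
such that for every $\gamma\in\mathcal G$ we can find
\begin{description}
\item[(i)] an element $Q\in1+f\C[f]$; we write $\langle S\rangle$ for the
$\C[f,1/Q]$-span of the monomials $y^u$, $u\in S$;
\item[(ii)] functions $\varphi\in fL\langle S\rangle$ and
$\sigma\in f^{-e}L\langle S\rangle$;
\item[(iii)] a derivation $\partial$ of $\cO(Y)[1/fQ]$ with
$\partial\log f,\ \partial\log y_i\in f^{-e}\langle S\rangle$;
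\end{description}
for which the form
$\Omega_0=(1+\varphi)\,y^{-\beta\gamma}L^{-m}\,dx\wedge dw$ satisfies
\begin{equation}\label{cong}
\partial\sigma\equiv1,\qquad\partial\log H\equiv0,\qquad
\Lie_\partial(\sigma^m\Omega_0)\equiv0\pmod{L^m}.
\end{equation}
\end{theo}

It will be essential that $S$ and $e$ do not depend on $\gamma$. Let $\C_0$ be
a countable algebraically closed subfield of $\C$ containing the coefficients
of $f$ and of the $g_i$. In the first three steps of the proof,
$\gamma_1,\gamma_2,\dots$ are algebraically independent over $\C_0$.

\medskip
{\bf Step I - Integration by parts on $U$.}
Put $f_1=f\prod_{i\le r}g_i^{\gamma_i}$. The forms $d\log g_i$ span every
cotangent space of $U$. So the pairs $(x,\gamma')\in(U\setminus\{f=0\})
\times\C^r$ with $d\log f+\sum\gamma'_i\,d\log g_i=0$ at $x$ form a variety of
dimension $r$, defined over $\C_0$. It follows that $d\log f_1$ has finitely
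many zeros on $U\setminus\{f=0\}$. Choose $Q\in1+f\C[f]$ vanishing at all of
them, and let $U_Q=U\cap\{Q\ne0\}$. On the affine variety
$U_Q\setminus\{f=0\}$ there is a vector field $\theta_0$ with
$\theta_0\log f_1=1$.

We claim that for some $K\geq1$ there is a relation
\begin{equation}\label{kash}
s^Kf_1^{s+1}=\sum_{j<K}s^jP_jf_1^{s+1},\qquad P_j\in\cD(U_Q).
\end{equation}
Near a point with $f\neq0$ we obtain one from $\theta_0$. Near a point with
$f=0$ there is one with holomorphic coefficients. Indeed, by Kashiwara
\cite[Theorem 5.3]{Ka1}, the module $\cD[s]f_1^s$ is coherent over $\cD$ near
the zeros of a holomorphic function $f_1$. Such a relation says that a section
of the quasi-coherent sheaf $\cO[1/f][s]f_1^{s+1}$ lies in a given
quasi-coherent subsheaf. By faithful flatness it therefore holds Zariski
locally. It persists when $K$ increases, and $U_Q$ is affine, so the claim
follows.

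Choose $k\ge\max(K,\deg b)$ and put $B(s)=b(s)(s+1)^{k-\deg b}$. Let
$\beta_1=\dots=\beta_r=-1$, and let $\beta_{r+1},\dots,\beta_{r+k}$ be the
roots of $B$. None of these numbers equals $s_0$. Put $A=\cO(Y)[1/fQ]$ and
$$
\Phi=H^sy^{-\beta\gamma}=f^s\prod_{i=1}^dy_i^{\gamma_i(s-\beta_i)}.
$$
For elements of $A[1/L][s]\Phi$ we write $\approx$ for equality modulo sums of
partial derivatives with respect to $x$ and $w$.

Integrating the functional equation by parts gives
$B(s)\Phi\approx f\psi\Phi$ with $\psi\in\cO(U)[s]$. The function $f\Phi$ is
the product of $f_1^{s+1}$ and a factor independent of $x$. Hence, integrating
(\ref{kash}) by parts, we can lower the degree of $\psi$ in $s$ as long as it
is at least $K$. We obtain
\begin{equation}\label{xside}
B(s)\Phi\approx f\psi\Phi,\qquad\psi\in\cO(U_Q)[s],\quad\deg_s\psi\le k-1.
\end{equation}
Only derivatives in $x$ were used, so (\ref{xside}) may be multiplied by
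functions of $w$.

\medskip
{\bf Step II - Integration by parts on $T$.}
We have
\begin{align*}
\partial_{w_1}\cdots\partial_{w_k}L^{k-m}&=(m-k)\cdots(m-1)\,L^{-m},\\
\partial_{w_1}\cdots\partial_{w_k}\Phi&=
\gamma_{r+1}\cdots\gamma_{r+k}\,B(s)\Phi/(w_1\cdots w_k).
\end{align*}
Together with (\ref{xside}) this gives, for some constant $c_0$,
$$
\frac\Phi{L^m}\approx\frac{c_0B(s)\Phi}{w_1\cdots w_kL^{m-k}}
\approx\frac{c_0f\psi\Phi}{w_1\cdots w_kL^{m-k}}.
$$
For any $\psi'\in A[1/L][s]$ we have
$\gamma_{r+1}(s-\beta_{r+1})\psi'\Phi\approx-\partial_{w_1}(w_1\psi')\Phi$.
So we can eliminate one power of $s$ at the cost of raising the order of the
pole along $L=0$ by one. Doing this at most $k-1$ times, we reach
$\Phi/L^m\approx f\psi_1\Phi/L^{m-1}$ with $\psi_1\in\cO(Y)[1/Q]$. Put
$\varphi=-fL\psi_1$. Then $H^s\Omega_0$ is exact, with a primitive whose
coefficients lie in $A[1/L][s]\Phi$.

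\medskip
{\bf Step III - A normal form along $\Gamma=\Spec A/L$.}
This is a formal version of Moser's argument. The derivation
$\partial_0=-\partial_{w_1}+(\gamma_{r+1}/w_1)\theta_0$ satisfies
$\partial_0L=1$ and $\partial_0H=0$. Its kernel on the $L$-adic completion
$\hat A$ gives an identification $\hat A=\cO(\Gamma)[[L]]$ in which $H$ is
independent of $L$. Write
$$
\Omega_0=\Bigl(\sum_{j\ge0}a_jL^j\Bigr)\frac{dL}{L^m}\wedge\omega,
\qquad a_j\in\cO(\Gamma),\quad a_0=1,
$$
where $\omega$ is $y^{-\beta\gamma}|_\Gamma$ times a volume form on $\Gamma$.
The residue of an exact form is exact. By Step II,
$$
a_{m-1}\omega=d\eta+s\,d\log H\wedge\eta,\qquad
\eta=\sum_{j\le l}s^j\eta_j,
$$
where each $\eta_j$ is $y^{-\beta\gamma}|_\Gamma$ times a regular form on
$\Gamma$.

The coefficient of $s^{l+1}$ gives $d\log H\wedge\eta_l=0$. The field
$\theta_0$ is tangent to $\Gamma$ and $\theta_0\log H=1$, so
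$\eta_l=d\log H\wedge\eta'$ with $\eta'=\iota_{\theta_0}\eta_l$. If $l\ge1$,
subtracting $s^{l-1}(d\eta'+s\,d\log H\wedge\eta')$ from $\eta$ lowers $l$. We
may therefore assume that $\eta$ is independent of $s$, so that
$d\eta=a_{m-1}\omega$ and $d\log H\wedge\eta=0$.

Define a vector field $\theta$ on $\Gamma$ by $\iota_\theta\omega=\eta$. Then
$\theta H=0$ and $\Lie_\theta\omega=a_{m-1}\omega$. The automorphism
$\exp(-L^{m-1}\theta)$ of $\hat A$ fixes $L$ and $H$, and it changes the
coefficient $a_{m-1}$ to zero. Composing our identification with it, we may
assume that $a_{m-1}=0$. Define $\sigma\in L+L^2\hat A$ by
$$
\frac{\sigma^{1-m}}{1-m}=\sum_{j\ne m-1}\frac{a_jL^{j+1-m}}{j+1-m}.
$$
Then $\hat A=\cO(\Gamma)[[\sigma]]$ and
$\sigma^m\Omega_0=d\sigma\wedge\omega$. With $\partial=\partial/\partial\sigma$
the relations (\ref{cong}) are equalities. Approximating $\sigma$ and
$\partial$ modulo $L^{m+2}$ by an element and a derivation of $A$, we obtain
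(\ref{cong}) in $A$.

\medskip
{\bf Step IV - Specialization.}
Expand $Q$ in powers of $f$. Write each of $\varphi/fL$, $\sigma/L$,
$\partial x_i$, $\partial w_j$, $\partial\log f$ and $\partial\log y_i$ as a
power of $Q^{-1}$ times a finite linear combination of Laurent monomials in
$f$ and $y$, using only $y$ for $\varphi/fL$. Do the same for the three
quotients by $L^m$ in (\ref{cong}). Keep the monomials and the powers of $Q$
fixed, and regard all the coefficients as unknowns. After clearing
denominators, the required identities form a finite system of polynomial
equations over $\C_0$ in these unknowns and in $\gamma$. The system has a
solution whose $\gamma$ is generic over $\C_0$. By Chevalley's theorem it has
one for every $\gamma$ in a non-empty Zariski open set. The monomials that we
fixed determine $S$ and $e$. \qed

\section{A stray pole on a cuspidal variety.}\label{scusp}

In this section we choose $\gamma$ rational and pinch $Y$ along $\Gamma$.

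\begin{theo}\label{cusp} There are a prime $q>3$, an affine space with a
coordinate $h$, and polynomials $F_1,\dots,F_c$ and
$\varepsilon_1,\dots,\varepsilon_c$ on it, such that the scheme
$V^*=\{F_1=\dots=F_c=0,\ h\ne0\}$ and its closure $V$ satisfy the following.
\begin{description}
\item[(1)] $V^*$ has codimension $c$. Its singular locus $\Gamma$ is smooth,
and along $\Gamma$ the scheme $V^*$ is locally analytically the product of the
cusp $t_2^3=t_1^q$ and a manifold.
\item[(2)] At every point of $V^*$, the vector $(\varepsilon_i)$ and the
partial derivatives of $(F_i)$ span $\C^c$.
\item[(3)] Let $W$ be the normalization of $V$ and $\Omega$ the Gelfand--Leray
form. Let $W_l$ be obtained from $W$ by the base change $h=\tau^{q^l}$. For
every $l\ge0$, the triple $(W_l,\tau,\Omega)$ has a stray pole with
denominator prime to $q$.
\end{description}
\end{theo}

Note that by {\bf(1)} the variety $W^*$ is smooth and homeomorphic to $V^*$,
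and $\Omega$ has divisor $-(2q-2)\Gamma$ on it.

Fix a projective log resolution $\tilde U\to U$ of $f$ which is an isomorphism
over $\{f\ne0\}$. Take $k$ and $\beta$ from Theorem \ref{residue}. Choose a
prime $q>\max(3,k)$ which divides no multiplicity of $f$ on $\tilde U$, and no
numerator or denominator of $s_0,\beta_1,\dots,\beta_d$. Put $m=2q-2$. Every
integer $\ge m$ lies in the semigroup generated by $3$ and $q$. Let
$\mathcal G$, $S$ and $e$ correspond to this $m$.

\medskip
{\bf Step I - A model independent of $\gamma$.}
For $\gamma\in\mathcal G$ consider the operator
$$
\rho(\psi)=\sum_{j<m}\frac{(-\sigma)^j}{j!}\,\partial^j\psi .
$$
If $\psi$ is a Laurent monomial in $f$ and $y$, then $\partial$ maps
$\psi\,\C[f,1/Q]$ into $\psi f^{-e}\langle S\rangle$. Put $e'=2me+1$. It
follows that there is a finite set $S'\supset S$, independent of $\gamma$,
such that
\begin{equation}\label{rho}
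\rho(\psi)-\psi\in fL\langle S'\rangle\quad\text{for }
\psi\in f^{e'}\C[f,1/Q]\text{ or }\psi\in f^{e'}y_i^{\pm1}\C[f,1/Q].
\end{equation}
Let $R$ be the normalization of the algebra generated by
\begin{equation}\label{gens}
f,\qquad f^{e'}y_i^{\pm1}\quad(1\le i\le d),\qquad
fL^2y^{2u}\quad(u\in S').
\end{equation}
Then $R\subset\cO(Y)$ and $R[1/f]=\cO(Y)[1/f]$. For $u\in S'$ the square of
$fLy^u$ lies in $fR$. So $fLy^u$ belongs to $R$ and vanishes on $\{f=0\}$.

Take the closure of $Y$ in $\Spec R\times(\PP^1)^d$ and extend to it the
resolution $\tilde U\times T\to Y$. We get a log resolution
$\tilde Y\to\Spec R$ of $\{f=0\}\cup\Gamma$, which is an isomorphism over
$\{f\ne0\}$. Here $\Gamma$ stands for the closure of $\{L=0,\ f\ne0\}$. Call a
component $E$ of $\{f=0\}$ in $\tilde Y$ \emph{inner} if the vector
$\ord_Ey\in\Z^d$ is zero, and \emph{outer} otherwise. The complement of the
outer components is $\tilde U\times T$.

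\medskip
{\bf Step II - The choice of exponents.}
Let $\nu_E=1+\ord_E(L^{-m}dx\wedge dw)$. With variables
$\alpha=(\alpha_1,\dots,\alpha_d)$, put
$$
\mathcal Z(s,\alpha)=\sum_I\chi\bigl(E_I^\circ\cap\{f=0\}\bigr)
\prod_{E\in I}\frac1{\nu_E+s\ord_Ef+\alpha\cdot\ord_Ey}.
$$
The hypersurface $L=0$ in $T$ has Euler characteristic $(-1)^{k-1}$, and
$\chi(T)=0$. So the terms without an outer component add up to
$$
(-1)^{k-1}\frac m{1-m}\,Z(U,f,dx;s),
$$
which has a pole at $s_0$ by Lemma \ref{open}. In every other term, each
Laurent coefficient at $s_0$ tends to zero as $\alpha\to\infty$ along a
general ray. Hence $\mathcal Z$ has a pole along $s=s_0$. Write
$\mathcal Z=(s-s_0)^{-j}P_1/P_2$, where $j\ge1$ and the polynomial
$\Pi(\alpha)=P_1(s_0,\alpha)P_2(s_0,\alpha)$ is not zero.

Now take a general $p\in\Z^d$, then a large positive multiple $a$ of $q$, and
set
$$
\gamma_i=\frac{p_i}{a-\beta_i},\qquad\alpha_i(s)=\gamma_i(s-\beta_i).
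$$
As $a\to\infty$ we have $a\gamma_i\to p_i$ and
$a\alpha_i(s_0)\to p_i(s_0-\beta_i)$. Since $s_0\ne\beta_i$ for every $i$,
both $\gamma$ and $\alpha(s_0)$ approach the origin from a general direction.
So they eventually avoid any hypersurface given in advance. We can thus
arrange that
\begin{description}
\item[(a)] $\gamma\in\mathcal G$ and $\Pi(\alpha(s_0))\ne0$;
\item[(b)] $\ord_Ef+\gamma\cdot\ord_Ey>0$ for every component $E$ of
$\{f=0\}$;
\item[(c)] $s_0\ord_Ef+\alpha(s_0)\cdot\ord_Ey\notin\Z$ for every outer $E$.
\end{description}
For {\bf(c)}, note that the second summand is non-zero and arbitrarily small.

The least common denominator $N$ of the $\gamma_i$ is prime to $q$. Define
$$
h=H^N,\qquad\Omega=H^a\Omega_0=(1+\varphi)f^ay^p\,\frac{dx\wedge dw}{L^m},
\qquad z_0=\frac{s_0-a}N.
$$
Both $h$ and $\Omega$ are single-valued, and $z_0$ has denominator prime to
$q$. By {\bf(b)}, the function $h$ lies in $R$ and has the same zeros as $f$.
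Put
$$
R_1=R\bigl[Q^{-1},(1-\varphi^m)^{-1}\bigr],\qquad W=\Spec R_1 .
$$
The two functions that we have inverted equal $1$ on $\{f=0\}$, so $W$
contains all of this fibre. As $m$ is even, $1+\varphi$ is a unit on $W$. Thus
$\Omega$ has divisor $-m\Gamma$ on $W^*$.

\medskip
{\bf Step III - The stray pole.}
With $s=a+Nz$ we have $Z(W,h,\Omega;z)=\mathcal Z(s,\alpha(s))$. By {\bf(a)}
this has a pole at $z_0$. Let $\lambda=\exp(2\pi iz_0)$ and $h_E=\ord_Eh$. The
number in {\bf(c)} is congruent to $z_0h_E$ modulo $\Z$, so
$\lambda^{h_E}\ne1$ for every outer $E$. The order of $\lambda$ is prime to
$q$. Hence also $(\lambda\zeta)^{h_E}\ne1$ whenever $\zeta$ is a root of unity
of $q$-power order.

So only inner components occur in formula (\ref{acampo}) for
$\chi_{\lambda\zeta}(W,h)$. The divisor $\Gamma$ plays no role in that
formula, and the strata which occur are products with $T$. The generators
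(\ref{gens}) are divisible by $f$ in $\cO(Y)$. Hence the map
$\tilde U\times T\to\Spec R$ contracts every torus $\{x\}\times T$ with
$f(x)=0$. Since $\chi(T)=0$, we conclude that $\chi_{\lambda\zeta}(W,h)=0$.
Writing $D=q^l$, we get
$$
\chi_{\lambda^D}(W_l,\tau)=\sum_{\zeta^D=1}\chi_{\lambda\zeta}(W,h)=0 .
$$

Let $\delta_I$ be the greatest common divisor of $D$ and the $h_E$, $E\in I$.
Over a point of $E_I^\circ\cap\{f=0\}$, the normalized base change of
$\tilde Y$ has $\delta_I$ points. Each is toric, up to a smooth factor, for
the cone $\R^I_{\ge0}$ and a sublattice of $\Z^I$ of index $D/\delta_I$. By
(\ref{toric}), the function $Z(W_l,\tau,\Omega;Dz)$ is obtained from
$Z(W,h,\Omega;z)$ by multiplying the term indexed by $I$ by $\delta_I^2/D$. A
term with a pole at $z_0$ involves a vertical $E$ with $\lambda^{h_E}=1$. Such
an $E$ is inner, so $h_E=N\ord_Ef$ is prime to $q$, and $\delta_I=1$. The
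polar part at $z_0$ is therefore just divided by $D$. Thus $Dz_0$ is a stray
pole of $(W_l,\tau,\Omega)$.

\medskip
{\bf Step IV - Pinching.}
From now on $A=\cO(W^*)$ and $\cO(\Gamma)=A/L$. By (\ref{cong}), the element
$\sigma$ generates $L\hat A$. The kernel of the derivation
$(\partial\sigma)^{-1}\partial$ identifies $\hat A$ with
$\cO(\Gamma)[[\sigma]]$. The congruences (\ref{cong}) then give
\begin{equation}\label{normal}
h^{\pm1}\in\cO(\Gamma)+\sigma^m\hat A,\qquad
\Omega\in(1+\sigma^m\hat A)\,\frac{d\sigma}{\sigma^m}\wedge\omega
\end{equation}
for a volume form $\omega$ on $\Gamma$. They also give
$\partial\rho(\psi)\equiv0\pmod{\sigma^{m-1}}$, and so
$\rho(\psi)\in\cO(\Gamma)+\sigma^m\hat A$, for all $\psi\in A$. Define
$$
A'=A\cap\cO(\Gamma)[[\sigma^3,\sigma^q]],\qquad R'=R_1\cap A'.
$$
The ring $A'$ contains $L^mA$, $h^{\pm1}$ and $\rho(A)$, and $R'[1/h]=A'$.

We claim that $R_1$ is integral over $R'$. Any element of $R_1\cap LA$ is
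integral, since its $m$-th power lies in $R'$. This covers $fL^2y^{2u}$ for
$u\in S'$, and all of $fL\langle S'\rangle$. For $\psi$ as in (\ref{rho}) we
have $\rho(\psi)\in R'$, so $\psi$ is integral. This covers the other
generators (\ref{gens}). It covers $1/Q$ too, which lies in
$\C[f]+f^{e'}\C[f,1/Q]$. Finally $(1-\varphi^m)^{-1}\in R'$. This proves the
claim.

By the Artin--Tate lemma $R'$ is finitely generated. Put $V=\Spec R'$. Its
normalization is $W$, and $W^*\to V^*$ is an isomorphism away from $\Gamma$.
The completion of $A'$ along the ideal $L^mA$ is
\begin{equation}\label{compl}
\cO(\Gamma)[[\sigma^3,\sigma^q]]=\cO(\Gamma)[[t_1,t_2]]/(t_2^3-t_1^q).
\end{equation}
Formally isomorphic germs are analytically isomorphic by Artin's theorem, so
the singularities of $V^*$ are as in {\bf(1)}. We have
$dt_1/t_2^2=3\,d\sigma/\sigma^m$. So by (\ref{normal}) the form $\Omega$
generates the dualizing sheaf of $V^*$.

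Embed $V$ in an affine space having $h$ as a coordinate. Let $\mathcal I$ be
the ideal of $V^*$ in $\{h\ne0\}$. By Lemma \ref{free} below we may assume
that $\mathcal I/\mathcal I^2$ is free. Lift a basis to
$F_1,\dots,F_c\in\mathcal I$. After rescaling the first basis vector by a unit
of $A'$ and clearing denominators, the $F_i$ are polynomials whose
Gelfand--Leray form is $\Omega$ times a power of $h$. Their zero scheme in
$\{h\ne0\}$ is a disjoint union $V^*\sqcup V'$. To remove $V'$, choose a
polynomial $g$ equal to a power $h^j$ on $V^*$ and to $0$ on $V'$. Then add a
coordinate $t_0$ and the equation $t_0g=h^j$. This changes the Gelfand--Leray
form by one more power of $h$. Now {\bf(1)} holds, and {\bf(3)} follows from
Step III.

The cokernel of the Jacobian matrix of $(F_i)$ on $V^*$ is
$\operatorname{Ext}^1(\Omega^1_{A'},A')$. It is supported on $\Gamma$, and by
(\ref{compl}) it is isomorphic to
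$\cO(\Gamma)[[t_1,t_2]]/(t_2^2,t_1^{q-1})$. So it is a cyclic module. A
polynomial vector $(\varepsilon_i)$ representing a generator satisfies
{\bf(2)}. \qed

\subsection{Auxiliary lemma.}

Adding a coordinate which vanishes on $V$ adds a free summand to the conormal
module. So it is enough to prove the following.

\begin{lemma}\label{free} The $A'$-module $P=\mathcal I/\mathcal I^2$ is
stably free.
\end{lemma}

\begin{proof} Since $V^*$ is a local complete intersection with trivial
dualizing sheaf, $P$ is projective and $\det P$ is trivial.

We first pull back to $A$. The conormal sequence
$$
0\to P\otimes A\to A^{n'}\to\Omega^1_{A'}\otimes A\to0
$$
is exact, where $n'$ is the dimension of the ambient space. Indeed the first
map is generically injective and $A$ is a domain. The kernel and cokernel of
$\Omega^1_{A'}\otimes A\to\Omega^1_A$ are supported on $\Gamma$. By
(\ref{compl}) they are obtained from $\C[[\sigma]]$-modules of finite length
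by tensoring with $\cO(\Gamma)$. So they are successive extensions of copies
of $A/L$, whose class in $K_0(A)$ is zero. As $A$ is regular and $\Omega^1_A$
is free, $P\otimes A$ is stably free. Adding a free summand to $P$, we may
assume that $P\otimes A$ is free.

A basis of $P\otimes A$ gives a basis of $P\otimes\cO(\Gamma)$. We lift the
latter to the nilpotent thickening $A'/L^mA$. The ring $A'$ is the fibre
product of $A$ and $A'/L^mA$ over $A/L^mA=\cO(\Gamma)[\sigma]/(\sigma^m)$. By
Milnor patching \cite[\S2]{Mi}, the module $P$ is obtained by gluing the two
free modules with a matrix over $A/L^mA$. By our choice of bases this matrix
is the identity modulo $\sigma$. Elementary row operations bring it to the
form $\operatorname{diag}(u,1,\dots,1)$. Elementary matrices lift to $A$, so
these operations do not change the glued module. Hence $P$ is the direct sum
of a free module and $\det P$.
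\end{proof}

\section{From the cuspidal variety to a polynomial.}\label{spol}

Here we finish the proof of Theorem \ref{main}. We use the two parts of
Theorem \ref{yomdin}, whose proof is independent of Sections \ref{sres} and
\ref{scusp}. The first step is to smooth the cusps.

\begin{lemma}\label{smooth} There are an affine space with a coordinate $h$,
polynomials $F_1,\dots,F_c$ on it, and a Zariski open neighbourhood
$\mathcal U$ of $\{h=0\}$, with the following property. The scheme
$\{F_1=\dots=F_c=0,\ h\ne0\}\cap\mathcal U$ is smooth of codimension $c$, and
its closure in $\mathcal U$ has a stray pole for the Gelfand--Leray form.
\end{lemma}

\begin{proof} Start with the data of Theorem \ref{cusp} and a new coordinate
$t$. By {\bf(2)}, the scheme $\{F_i=t\varepsilon_i,\ h\ne0\}$ is smooth of
codimension $c$ along $t=0$. Let $\Sigma$ be the locus where it is not. Then
$t$ is a unit on $\Sigma$, so $h^j=t\psi$ on $\Sigma$ for some $j\geq0$ and
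some polynomial $\psi$. Replacing $\varepsilon_i$ by $h^{j+1}\varepsilon_i$
amounts to substituting $h^{j+1}t$ for $t$. After this change the closure
$\overline\Sigma$ does not meet $\{ht=0\}$. Let $X$ be the closure of our
scheme with $\overline\Sigma$ removed. Then $X^*$ is smooth, its
Gelfand--Leray form is a volume form, and $G=t$ cuts out $V^*$ in $X^*$.

The Milnor fibre of the cusp $t_2^3=t_1^q$ is connected, and the eigenvalues
on its first cohomology have order $3q$. So $\psi_{G,1}\C=\C_{V^*}$, and
$\psi_{G,\mu}\C=0$ unless $\mu$ has order $1$ or $3q$. By Lemma \ref{iter},
the $\eta$ for which some $\kappa_{\mu,\eta}$ is non-zero form a finite set of
roots of unity. The base change $h=\tau^{q^l}$ replaces them by their $q^l$-th
powers, and these have order prime to $q$ if $l$ is large. We make this base
change and write $h$ again for $\tau$. The new Gelfand--Leray form is the
pull-back of the old one, up to a constant and a power of $\tau$. So we now
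have
\begin{equation}\label{qpart}
\kappa_{\mu,\eta}=0\quad\text{whenever $q$ divides the order of $\eta$},
\end{equation}
and $(W,h,\Omega)$ still has a stray pole $z_0$ with denominator prime to $q$.
Put $\lambda=\exp(2\pi iz_0)$. Since $W^*\to V^*$ is a homeomorphism, we have
$\kappa_{1,\lambda}=0$.

Choose a log resolution of $Gh$ which over $X^*$ is the minimal embedded
resolution of the family of cusps. The strict transform $E_0$ of $V$ has
$G_0=\nu_0=1$. Every other horizontal component has $G_i>\nu_i$. Indeed, blow
up a point at which a plane curve has multiplicity $m'$ and which lies on
earlier exceptional curves $E_j$. The new curve has
$$
G_i-\nu_i=m'-2+\sum_j(G_j-\nu_j+1).
$$
This is $1$ for the first blow-up, where $m'=3$, and is positive afterwards by
induction.

Let $\Omega_X$ be the Gelfand--Leray form of $X$. The residue of $\Omega_X/t$
along $E_0$ is $\pm\Omega$, and its order along $E_0\cap E_i$ is
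$\nu_i-G_i-1$. So the function $\cR$ of Theorem \ref{yomdin} is
$Z(W,h,\Omega;z)$. Apply part {\bf(1)} of that theorem with $M$ large and
prime to $q$. The variety $X_M$ is given near $h=0$ by the equations
$F_i=h^M\varepsilon_i$, and $X_M^*$ is smooth. The number $z_0$ is a pole for
its Gelfand--Leray form, and
$$
\chi_\lambda(X_M,h)=\kappa_{1,\lambda}
+\sum_{\mu\text{ of order }3q}\kappa_{\mu,\lambda\mu^{-M}}.
$$
The order of each $\lambda\mu^{-M}$ is divisible by $q$. By (\ref{qpart}) the
right hand side is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the data of Lemma \ref{smooth}. Call the closure $V$, the form $\Omega$
and the stray pole $z_0$, and let $\lambda=\exp(2\pi iz_0)$. Adding a
coordinate and the equation that it vanishes, we may assume $c\ge2$.
Multiplying $F_1$ by $h$ if necessary, we may assume $z_0\ne0$. On
$X=\mathcal U\times\Af^c$, with its standard volume form, consider
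$$
G=\xi_1F_1+\dots+\xi_cF_c,\qquad F=G-h^M .
$$

Let $\tilde{\mathcal U}\to\mathcal U$ be a log resolution of the ideal
$(F_1,\dots,F_c)$ and of $h$, which over $\{h\ne0\}$ is the blow-up of $V^*$.
We can assume that the closure $E_0'$ of the exceptional divisor of this
blow-up is smooth. On $\tilde{\mathcal U}\times\Af^c$, the function $G$ is the
product of a local generator of the ideal and a linear form in $\xi$ whose
coefficients have no common zero. So this is a log resolution of $Gh$. Its
horizontal divisors are $E_0=E_0'\times\Af^c$, with $(G_0,\nu_0)=(1,c)$, and a
bundle of hyperplanes $E_1$, with $(G_1,\nu_1)=(1,1)$.

We compute $\cR$. A hyperplane in $\Af^c$ has Euler characteristic $1$, and
its complement has Euler characteristic $0$. So $\cR$ is $1/(1-c)$ times the
corresponding sum over the strata of $E_0'$. The map
$E_0'\to V\times\PP^{c-1}$ is proper, and it is an isomorphism over
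$\{h\ne0\}$. On the chart where $F_1$ generates the ideal, the residue of
$dx/F_1^c$ along $E_0'$ is
$$
\pm\,\Omega\wedge d(F_2/F_1)\wedge\dots\wedge d(F_c/F_1).
$$
Its order along the trace of $E_i$ is $\nu_i-cG_i-1$. The same holds on the
other charts. By \S\ref{szeta}, the part of the sum lying over a point of
$\{x\}\times\PP^{c-1}$ is therefore $Z_x(V,h,\Omega;z)$. Integrating, we find
$$
\cR(z)=\frac c{1-c}\,Z(V,h,\Omega;z),
$$
which has a pole at $z_0$.

Let $M$ be large, and put $s_1=-c+z_0/M$ and $\Lambda=\exp(2\pi is_1)\neq1$.
By Theorem \ref{yomdin}{\bf(2)}, the number $s_1$ is a pole of
$\int_{\{G=h=0\}}Z_x(F;s)\,d\chi$. So it is a pole of $Z_{o'}(F;s)$ for some
point $o'$. Now regard $F$ as a polynomial on the whole affine space. At a
singular point of $F=0$ all the $F_i=\partial F/\partial\xi_i$ vanish, and
hence $G=h=0$. Thus the remaining points of $F^{-1}(0)$ contribute only the
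pole $-1$ and the eigenvalue $1$. In particular $s_1$ is a pole of the global
zeta function.

It remains to compute $\chi_\Lambda(X,F)$ on $\{G=h=0\}$. The critical locus
of $G$ on $X^*$ is $V^*\times0$. Along it, $G$ is the pull-back of a fixed
non-degenerate quadratic form on $\C^{2c}$ by the submersion $(F_i,\xi_i)$. So
the cohomology sheaves of $\psi_G\C$ are $\C_{\{G=0\}}$ in degree $0$ and
$\C_{V^*\times0}$ in degree $2c-1$, both with trivial monodromy. By Theorem
\ref{yomdin}{\bf(2)},
$$
\chi_\Lambda(X,F)=\chi_\lambda(\C_{\{G=0\}},h)-\kappa_{1,\lambda}
=\chi_\lambda(\C_{V^*\times0},h)=0 .
$$
By Lemma \ref{denef}, $\Lambda$ is not an eigenvalue of $F$ at any point.
\end{proof}

Theorem \ref{main} shows that part {\bf(1)} of Conjecture \ref{conj} implies
part {\bf(2)}. The converse is the theorem of Malgrange and Kashiwara. This
proves Theorem \ref{equiv}.

\section{Perturbation by a high power.}\label{syom}

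Let $(X,h)$ be a degeneration with $X^*$ smooth, and let $\Omega$ be a volume
form on $X^*$. Let $G$ and $\pi$ be as in Lemma \ref{iter}, and put
$\nu_i=1+\ord_{E_i}\Omega$. Suppose that $E_0$ is a smooth union of horizontal
components with $G_0=1$ and $\nu_0=c$. Suppose also that $\nu_i\ne cG_i$ for
every other horizontal component. Define
$$
\cR(z)=\sum_{I\ni0}\chi\bigl(E_I^\circ\cap\{h=0\}\bigr)
\prod_{i\in I\setminus\{0\}}\frac1{\nu_i-cG_i+h_iz}.
$$

\begin{theo}\label{yomdin} Let $z_0$ be a pole of $\cR$, let
$\lambda=\exp(2\pi iz_0)$, and let $M$ be a sufficiently large integer.
\begin{description}
\item[(1)] Assume $c=1$. After replacing $X$ by a neighbourhood of $X_0$, the
hypersurface $G=h^M$ of $X^*$ is smooth. Let $X_M$ be its closure. Then $z_0$
is a pole of $Z(X_M,h,\Omega/d(G-h^M);z)$, and
$$
\chi_\lambda(X_M,h)=\sum_\mu\kappa_{\mu,\lambda\mu^{-M}}.
$$
\item[(2)] Assume that $c\ge2$, that $z_0\ne0$, that $X$ is smooth with volume
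form $\Omega$, and that $G_i=1$ for all horizontal $E_i$. Put $F=G-h^M$,
$s_1=-c+z_0/M$ and $\Lambda=\exp(2\pi is_1)$. Then $s_1$ is a pole of
$\int_{\{G=h=0\}}Z_x(X,F,\Omega;s)\,d\chi$, and on $\{G=h=0\}$ we have
$$
\chi_\Lambda(X,F)=\chi_\lambda(\C_{\{G=0\}},h)-\kappa_{1,\lambda}.
$$
\end{description}
\end{theo}

\begin{proof} We take $M$ so large that $Mh_j>G_j$ for all vertical $E_j$. We
compute the contribution of a point $P\in E_I^\circ\cap\{h=0\}$ and then
integrate over $P$.

Suppose first that $I$ has no horizontal element. Then $G-h^M$ is $G$ times a
unit at $P$. In case {\bf(1)} such a point contributes nothing. In case
{\bf(2)} it contributes poles and eigenvalues from a finite set independent of
$M$. As $z_0\ne0$, the numbers $s_1$ and $\Lambda$ avoid any such set when $M$
is large.

So assume that $I$ has a horizontal element. Rescale a vertical coordinate and
then a horizontal one, so that $h$ and $G$ become monomials \'etale locally.
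We regard $\nu$, $G$ and $h$ as linear forms on $C=\R_{\ge0}^I$, with basis
vectors $\mathbf e_i$. Let $C^+$, $C^0$ and $C^-$ be the parts of $C$ where
$G\le Mh$, $G=Mh$ and $G\ge Mh$. The rays of $C^0$ are spanned by
$$
\rho_{ij}=(Mh_j-G_j)\mathbf e_i+G_i\mathbf e_j\qquad
(i\text{ horizontal},\ j\text{ vertical}).
$$
The other rays of $C^+$ are the vertical $\mathbf e_j$, and the other rays of
$C^-$ are the horizontal $\mathbf e_i$. Let $\delta$ be the greatest common
divisor of the coefficients of $G-Mh$. Put $\ell=\nu-cG+zh$. Then
$$
\ell(\rho_{ij})=(Mh_j-G_j)(\nu_i-cG_i)+G_i(\nu_j-cG_j+zh_j).
$$
For $i\ne0$ and $M$ large, this does not vanish at $z_0$. Hence $J(C^0;\ell)$
is regular at $z_0$ if $0\notin I$.

If $0\in I$, then $\delta=1$. Let $D^\pm$ be the intersections of $C^\pm$ with
the face $\R_{\ge0}^{I\setminus\{0\}}$. When $D^-$ has smaller dimension than
this face, we set $J(D^-;\cdot)=0$. Projection along $\mathbf e_0$ identifies
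$C^0$ with $D^+$, together with their lattices, and $\ell(\mathbf e_0)=0$.
Therefore
\begin{equation}\label{wall}
J(C^0;\ell)=\prod_{i\in I\setminus\{0\}}\frac1{\nu_i-cG_i+h_iz}-J(D^-;\ell).
\end{equation}
The rays of $D^-$ are the $\mathbf e_i$ and $\rho_{ij}$ with $i\ne0$
horizontal. So the last term is regular at $z_0$.

\medskip
{\bf Case (1).} The strict transform of $G=h^M$ is given near $P$ by a
binomial. It is smooth where $h\ne0$, which gives the first assertion because
$\pi$ is proper. Its normalization consists of $\delta$ copies of the toric
variety of $C^0$, times a smooth factor. On each of them, $\Omega/d(G-h^M)$ is
the product of a unit, the monomial $\nu-G$ and the invariant form. By
(\ref{toric}) the contribution of $P$ to the zeta function is
$\delta J(C^0;\ell)$. By (\ref{wall}), the zeta function differs from $\cR$ by
a function regular at $z_0$.

Apply (\ref{acampo}) to a toric resolution. The point $P$ contributes to
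$\chi_\lambda(X_M,h)$ only if $C^0$ is a ray, that is, if $I=\{i,j\}$. Then
there are $\delta$ branches, and on each of them $h$ has order
$G_ih_j/\delta$. So the contribution is $\delta$ if
$\lambda^{G_ih_j/\delta}=1$, and $0$ otherwise. Since
$\delta=\gcd(G_i,Mh_j-G_j)$, this is the number of $\mu$ with $\mu^{G_i}=1$
and $\mu^{Mh_j-G_j}=\lambda^{h_j}$. The formula now follows from
Lemma \ref{iter}.

\medskip
{\bf Case (2).} A regular subdivision of $C$ refining $C^+$ and $C^-$ resolves
$F$ near $P$. The strict transform of $F=0$ misses the fixed points. It meets
the one-dimensional orbit of each maximal cone of $C^0$ in $\delta$ points.
Its other intersections with orbits have Euler characteristic zero. Put
$z=M(s+c)$, so that $\nu+sG=\nu+sMh=\ell$ on $C^0$. The contribution of $P$ to
the zeta function is
\begin{equation}\label{three}
J(C^+;\nu+sG)+J(C^-;\nu+sMh)-\frac{\delta s}{s+1}\,J(C^0;\ell).
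\end{equation}
All the $\nu_i$ are positive. So for large $M$ the rays $\mathbf e_i$ and
$\mathbf e_j$ give no pole at $s_1$, and only the rays $\rho_{0j}$ can give
one. Suppose then that $0\in I$. Integrating in the direction $\mathbf e_0$ we
get
\begin{align*}
J(C^+;\nu+sG)&=\frac{J(D^+;\nu+sG)-J(C^0;\ell)}{c+s},\\
J(C^-;\nu+sMh)&=\frac{J(D^-;\nu+sMh)+J(C^0;\ell)}{c}.
\end{align*}
The cones $D^\pm$ contain no $\rho_{0j}$. Up to a function regular at $s_1$,
the expression (\ref{three}) is thus $J(C^0;\ell)$ multiplied by
$$
\frac1c-\frac1{c+s}-\frac s{s+1}=\frac{(1-c)\,s\,(s+c+1)}{c\,(c+s)(s+1)}.
$$
This factor is finite and non-zero at $s_1$, because $c\ge2$ and $s_1$ is
close to $-c$ but different from it. By (\ref{wall}) the integral has the same
polar part at $s_1$ as this factor times $\cR(M(s+c))$. So $s_1$ is a pole.

For the eigenvalues, split $\{F\ne0\}$ into the pieces $\{h=0\}$, $\{G=0\}$
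and $\{Gh\ne0\}$, and use additivity. On the first piece $F=G$, so it does not
contribute to $\chi_\Lambda$ for large $M$. On the second $F=-h^M$, so it
contributes $\chi_{\Lambda^M}(\C_{\{G=0\}},h)$, and $\Lambda^M=\lambda$.

Over the third piece $\pi$ is an isomorphism, so we may compute on the toric
resolution. The points over $P$ that count are those lying on a single
component of $\{FGh=0\}$. They form the orbits of the interior rays, with the
strict transform removed. Such a set has non-zero Euler characteristic only
when $I=\{i,j\}$ and the ray is $C^0$. As $G_i=1$, the Euler characteristic is
then $-1$, and $F$ has order $Mh_j$ along the ray. So $P$ contributes $-1$ if
$\lambda^{h_j}=1$, and $0$ otherwise. By Lemma \ref{iter} these contributions
add up to $-\kappa_{1,\lambda}$.
\end{proof}

\end{document}
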